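\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the Finest Refinements of Nash Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kohlberg and Mertens listed properties that a refinement of Nash equilibrium should have, and Mertens showed that the list is consistent. This paper determines how selective a refinement with these properties can be. On the domain of all finite games, the finest solution concepts that satisfy existence, connectedness, perfection, forward induction and the small worlds axiom correspond one-to-one to the prime numbers. In generic extensive-form games, the concept attached to $p$ predicts exactly Mertens' $p$-stable outcomes, so no theory satisfying the axioms can improve on them. In nongeneric games it is strictly finer than $p$-stability. The proof rests on a counterpart, for arbitrary sets of equilibria, of the theorem of Govindan, Laraki and Pahl on sustainable equilibria. We attach an integer to each open set of strategy profiles, and show that finitely many such sets can be made to capture all perfect equilibria of a larger game iff their integers have greatest common divisor one.
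\end{abstract}

\maketitle

\section{Introduction}

Kohlberg and Mertens \cite{KM} propose that a refinement of Nash equilibrium be judged by its properties. Every game should have a solution; a solution should be a connected set of admissible equilibria; it should survive the deletion of strategies that are inferior replies to it; and so on. Mertens \cite{M89,M91,M92} adds the small worlds axiom, which says that outsiders who cannot affect a group of players are irrelevant to what we predict for that group. For each prime $p$ he constructs a solution concept, {\it $p$-stability}, that has all these properties. His definition counts the equilibria of perturbed games in homology modulo $p$. It leaves open whether some other definition could meet the same requirements and discard more.

One would certainly like to discard more. Myerson \cite{My97} argues that the mixed equilibrium of the Battle of the Sexes, which is stable, could not last as a social norm. Hofbauer \cite{H} formalizes this view by calling an equilibrium {\it sustainable} if adding and deleting inferior replies can make it unique. Von Schemde and von Stengel \cite{vSvS} for two players, and Govindan, Laraki and Pahl \cite{GLP} in general, prove that a regular equilibrium is sustainable iff its index is $+1$. Their theorem puts a limit on refinement, for a theory that always makes a prediction and ignores inferior replies has to accept every sustainable equilibrium. The argument covers isolated equilibria, but some games have no component of index $+1$ at all. Among the questions left open in \cite{GLP} is what happens when players may be added as well as strategies.

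In this paper we allow the addition of players, in the way that the small worlds axiom permits, and we find the exact limit on refinement in all finite games. To an open set $U$ of strategy profiles we attach a nonnegative integer, its {\it order}. Roughly, the order is the least positive number of equilibria in $U$, counted with signs, that can be selected continuously as the players' trembles vary. A connected set of perfect equilibria is {\it $p$-sustainable} if none of its neighborhoods has order divisible by $p$.

Our main result is that $p$-sustainability satisfies the axioms, and that every solution concept satisfying them must, for some prime $p$ that does not depend on the game, have solutions arbitrarily near every $p$-sustainable set. Different primes give incomparable concepts. Thus there is exactly one finest theory for each prime. In generic extensive-form games its outcomes are the $p$-stable ones, so on that domain Mertens' definition cannot be improved. In general it can: there are sets that are stable for every prime and have no $p$-sustainable set nearby.

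To illustrate, consider the Battle of the Sexes.
$$
\begin{array}{c|c|c|}
\multicolumn{1}{c}{} & \multicolumn{1}{c}{l} & \multicolumn{1}{c}{r}\\ \cline{2-3}
t & (3,2) & (0,0)\\ \cline{2-3}
b & (0,0) & (2,3)\\ \cline{2-3}
\end{array}
$$
The mixed equilibrium has index $-1$. It remains an equilibrium under all small trembles, so its neighborhoods have order one. We will add outsiders, one of whom can sound an alarm. While the alarm is off, the outsiders have no effect on the two original players. In every perfect equilibrium of the larger game the alarm is an inferior reply and the original players play the mixed equilibrium. A theory that satisfies the axioms must therefore accept that equilibrium.

Why do primes appear? Suppose that a theory rejects two sets, in two unrelated games, whose orders are $3$ and $2$. We place the games side by side and subtract the second selection from the first, which gives a system of equations of degree one. By Hopf's theorem the system extends, with no new solutions, to one that outsiders can be induced to solve. The solution they find names one of the two games, and an alarm then confines the players of that game to the rejected set. The theory is left with nothing to predict. Hence the orders of all the sets that it rejects have a common prime divisor. As in \cite{GLP}, Hopf's theorem is what removes the unwanted equilibria. The new difficulty is that the alarm must be an inferior reply, so that it acts only through a tremble of unknown size. All computations by the outsiders therefore have to be exact, although the outsiders tremble too.

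The closest work on stability goes in the opposite direction. Govindan and Wilson \cite{GW12,GW25} show that backward induction and suitable invariance axioms allow {\it only} stable outcomes in generic games; we identify the outcomes that {\it must} be allowed. Their metastability \cite{GW08} keeps Mertens' properties while discarding less than he does. Mertens \cite{M91} arrives at primes by using a decomposition axiom to choose among coefficients for homology; we do not assume any form for the definition. Norde et al.\ \cite{N} and Brandl and Brandt \cite{BB} show that certain consistency axioms, which stable sets violate, permit no refinement at all. Our selections are in the spirit of Dold's parametrized fixed-point theory \cite{D}. In effect they replace homology by stable homotopy, though no knowledge of that theory is needed.

Section 2 gives the definitions and states the theorems. Section 3 constructs the larger game. Section 4 classifies the finest solution concepts, and Section 5 compares them with stability. Section 6 concludes. An appendix proves an approximation lemma.

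\section{Definitions and statement of the main theorems}

A game $G$ has a finite nonempty set of players and, for each player $n$, a finite nonempty set $S_n$ of pure strategies. Let $A$ be the disjoint union of the $S_n$ and let $\Sigma\subset\R^A$ be the set of mixed-strategy profiles. For $s\in S_n$, let $g_s(\sigma)$ be $n$'s payoff from $s$ against $\sigma$. We view $g$ as a polynomial map from $\R^A$ to itself. A pure strategy is an {\it inferior reply} if it is not a best reply.

For $0<\delta<1/|A|$, let $D_\delta=[0,\delta]^A$ be the cube of {\it trembles}. For $\eta\in D_\delta$, the perturbed game $G(\eta)$ restricts the players to $\Sigma(\eta)=\{\sigma\in\Sigma\mid\sigma\ge\eta\}$. A profile $\sigma\in\Sigma(\eta)$ is an equilibrium of $G(\eta)$ iff $\sigma_s=\eta_s$ for each inferior reply $s$, or equivalently
\begin{equation}\label{vi}
g(\sigma)\cdot(\sigma'-\sigma)\le0\qquad\text{for all }\sigma'\in\Sigma(\eta).
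\end{equation}
Let $E$ be the set of such pairs $(\eta,\sigma)$. A profile is {\it $\eps$-perfect} if it is completely mixed and gives probability at most $\eps$ to each inferior reply. A {\it perfect equilibrium} is a limit of such profiles as $\eps\to0$. The perfect equilibria form a closed set.

We use four facts about semi-algebraic sets from \cite{BCR}: the Tietze extension theorem (2.6.9), the finiteness theorem (2.7.2), the triangulation theorem (9.2.1), and Hardt's theorem (9.3.2). The last says that the target of a continuous semi-algebraic map has a finite semi-algebraic partition over each piece of which the map is a product projection.

\subsection{Solution concepts}
Say that $G$ is a {\it small world} of a game $H$ if the players of $G$ are players of $H$, with the same strategies, and their payoffs in $H$ are their payoffs in $G$ whatever the remaining players do. A {\it solution concept} $\Phi$ assigns to every game a collection of nonempty closed subsets of $\Sigma$, its {\it solutions}. We consider five axioms.

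\begin{itemize}
\item \textbf{A1 Existence:} Every game has a solution.
\item \textbf{A2 Connectedness:} Solutions are connected.
\item \textbf{A3 Perfection:} Solutions consist of perfect equilibria.
\item \textbf{A4 Forward induction:} If a pure strategy is an inferior reply to every profile in a solution, then the solution contains a solution of the game obtained by deleting that strategy.
\item \textbf{A5 Small worlds:} If $G$ is a small world of $H$, then the projection of each solution of $H$ contains a solution of $G$.
\end{itemize}
All five are among the properties that Mertens establishes for his stable sets \cite{M89,M92}.

Write $\Phi\preceq\Psi$, and say that $\Phi$ is {\it at least as fine as} $\Psi$, if in every game each open set that contains a $\Phi$-solution contains a $\Psi$-solution. Thus $\Phi$ rules out every region that $\Psi$ rules out.\footnote{If the $\Psi$-solutions of each game are closed under Hausdorff limits, this is the familiar relation that every $\Phi$-solution contains a $\Psi$-solution.} Two concepts are {\it equivalent} if each is at least as fine as the other. A concept $\Phi$ is {\it finest} if it satisfies A1--A5 and is equivalent to every $\Psi\preceq\Phi$ that satisfies them.

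\subsection{Selections and their degree}\label{sec selections}
A selection of equilibria may have several branches. We describe the branches as the solutions of $m$ equations in $m$ auxiliary unknowns.

\begin{definition}
A {\it system} over $D=D_\delta$ consists of a relatively open set $O\subseteq D\times\R^m$, where $m\ge1$; a continuous map $F:O\to\R^m$ whose zero set $Z$ is compact; and a continuous {\it label} $\tau:O\to\R^A$. Its {\it graph} is $\{(\eta,\tau(\eta,z))\mid(\eta,z)\in Z\}$. Its {\it degree} is the Brouwer degree of $F(\eta,\cdot)$ at $0$. It is a {\it selection in} $U\subseteq\Sigma$ if its graph lies in $E$ and $\tau(Z)\subseteq U$.
\end{definition}

By homotopy invariance the degree does not depend on $\eta$. In particular it is unchanged by restriction to a smaller cube or to a face. The equations need have nothing to do with best replies. For instance, any continuous single-valued choice of equilibria is a selection of degree one, with $F(\eta,z)=z$.

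The degrees of the selections in $U$, with $\delta$ and $m$ arbitrary, form a subgroup of $\Z$. Indeed, the empty system has degree zero, and changing the sign of one equation changes the sign of the degree. To add two selections, restrict them to a common cube, equalize $m$ by appending equations $z'=0$, and shrink and translate the domains until they are disjoint.

\begin{definition}
For $U$ open in $\Sigma$, the {\it order} $d(G,U)$ is the nonnegative generator of this subgroup. For a prime $p$, a compact connected set of perfect equilibria is {\it $p$-sustainable} if $p\nmid d(G,U)$ for each of its open neighborhoods $U$. The concept $\Phi_p$ selects the $p$-sustainable sets.
\end{definition}

The next lemma, proved in the Appendix, turns approximate selections into exact ones.

\begin{lemma}\label{approx}
Let $X\subseteq D\times\Sigma$ be compact and semi-algebraic. There is $\eps>0$ with the following property. If a system over $D$ has degree $k$ and its graph lies in the open $\eps$-neighborhood of $X$, then some semi-algebraic system over $D$ has degree $k$ and graph contained in $X$.
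\end{lemma}

In particular, selections in an open set $U$ can be taken to be semi-algebraic: use $X=E\cap(D\times K)$, where $K$ is compact and semi-algebraic and $\tau(Z)\subseteq K\subseteq U$.

\subsection{Statement of the main theorems}
The following is our version of Hofbauer's definition. It concerns several sets at once.

\begin{definition}\label{def sust}
Let $U^i$ be an open set of profiles of a game $G^i$, for $i=1,\dots,r$. The list $(G^i,U^i)_i$ is {\it sustainable} if there is a game $H$ such that, for every connected set $K$ of perfect equilibria of $H$, there is an $i$ for which:
\begin{enumerate}
\item $G^i$ is a small world of a game obtained from $H$ by deleting strategies that are inferior replies to every profile in $K$;
\item $K$ projects into $U^i$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm sust}
A list $(G^i,U^i)_i$ is sustainable iff the orders $d(G^i,U^i)$ have greatest common divisor one.
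\end{theorem}

\begin{theorem}\label{thm main}
\begin{enumerate}
\item[(a)] For each prime $p$, $\Phi_p$ satisfies A1--A5.
\item[(b)] If $\Phi$ satisfies A1--A5, then $\Phi_p\preceq\Phi$ for some prime $p$.
\item[(c)] If $\Phi_p\preceq\Phi_q$, then $p=q$.
\end{enumerate}
Consequently, up to equivalence, the finest solution concepts are exactly $\Phi_2,\Phi_3,\Phi_5,\dots$.
\end{theorem}

Proposition \ref{more} shows that $\Phi_p$ also satisfies backward induction, iterated dominance, invariance and decomposition. The definition of $p$-stability is recalled in Section 5.

\begin{theorem}\label{thm stable}
\begin{enumerate}
\item[(a)] Every $p$-sustainable set contains a $p$-stable set.
\item[(b)] Fix a finite game tree with perfect recall. For all payoffs outside a lower-dimensional semi-algebraic set, and all primes $p$, the outcomes of the $p$-sustainable sets are exactly the outcomes of the $p$-stable sets.
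\item[(c)] For each prime $p$, some game has an open set that contains no $p$-sustainable set, but contains a set that is $q$-stable for every prime $q$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $\Phi$ satisfy A1--A5. There is a prime $p$ such that $\Phi$ has a solution in every Nash component whose index is not divisible by $p$, and predicts every $p$-stable outcome of every generic extensive-form game. In particular, every regular equilibrium is by itself a solution.
\end{corollary}

\section{Proof of sufficiency in Theorem \ref{thm sust}}

Suppose that the orders of $(G^i,U^i)_i$ have greatest common divisor one. We build $H$ in the steps below. Necessity is proved in subsection \ref{wrap}.

\subsection{A global system with no other zeros}
Choose semi-algebraic selections in the sets $U^i$ whose degrees add up to one. We may assume that they are defined over cubes $D^i=[0,\delta]^{A^i}$ with a common $\delta\le1/8$. Regard each as a system over $D=\prod_iD^i$ that ignores the other factors, and add them as in subsection \ref{sec selections}. This gives a semi-algebraic map $F:O\to\R^m$ of degree one. Its zero set $Z$ is a disjoint union of compact semi-algebraic sets $Z^i$. At a point of $Z^i$ over $\eta=(\eta^1,\dots,\eta^r)$, the label $\tau^i$ belongs to $U^i$ and is an equilibrium of $G^i(\eta^i)$. In this section $|\cdot|$ is the Euclidean norm.

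\begin{lemma}\label{hopf}
There are a unit vector $\xi_0\in\R^{m+1}$ and a continuous semi-algebraic map $\bar F:D\times\R^{m+1}\to\R^{m+1}$ such that $\bar F(\eta,w)=w-\xi_0$ when $|w|\ge2$, and such that the zero set of $\bar F$ is semi-algebraically homeomorphic to $Z$ by a map that preserves $\eta$.
\end{lemma}

\begin{proof}
Shrink $O$ to a bounded semi-algebraic neighborhood of $Z$, so that $F$ is continuous on its closure and $|F|\ge\beta>0$ on its relative boundary. Identify $\R^m\cup\{\infty\}$ with the unit sphere $S^m$ by stereographic projection, and fix $\xi_0\in S^m$. Let $\chi:\R^m\to S^m$ be a continuous semi-algebraic map that sends $0$ to $\xi_0$, sends $\{|y|\ge\beta\}$ to $-\xi_0$, and is an orientation-preserving homeomorphism from $\{|y|<\beta\}$ to $S^m\setminus\{-\xi_0\}$. Define $f:D\times S^m\to S^m$ to be $\chi\circ F$ on $O$ and $-\xi_0$ elsewhere. Then $f$ is continuous, $f^{-1}(\xi_0)=Z$, and each $f(\eta,\cdot)$ has degree one.

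By Hopf's theorem a self-map of $S^m$ of degree one is homotopic to the identity. As $D$ is contractible, there is a homotopy $f_t$, $t\in[1,2]$, from $f_1=f$ to the projection $f_2(\eta,\xi)=\xi$. We can make it semi-algebraic: approximate it within $1/4$ by a polynomial map $P_t$, and normalize $P_t+(2-t)(f_1-P_1)+(t-1)(f_2-P_2)$. Put $f_t=f_1$ for $t\le1$ and $f_t=f_2$ for $t\ge2$, and let
$$\bar F(\eta,t\xi)=t\,f_t(\eta,\xi)-\xi_0\qquad(t\ge0,\ \xi\in S^m).$$
This vanishes iff $t=1$ and $f(\eta,\xi)=\xi_0$.
\end{proof}

From now on we identify $Z$ with the zero set of $\bar F$. Extend each $\tau^i$ from $Z^i$ to a continuous semi-algebraic map from $D\times[-4,4]^{m+1}$ to $[0,1]^{A^i}$.

\subsection{Players who compute}
A {\it binary player} has two strategies, and we identify him with the probability $x$ of the first. His {\it incentive} is the payoff of the first strategy less that of the second. Any function that is affine in the mixed strategy of each other player can serve as an incentive. Call play {\it nearly optimal} if it gives probability at most $1/8$ to each inferior reply. In a nearly optimal profile, $x\ge7/8$ if the incentive is positive and $x\le1/8$ if it is negative.

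It is well known that players can evaluate arithmetic circuits \cite{DGP} and semi-algebraic functions \cite{L,VV} in Nash equilibrium. We need a version that stays exact under trembles.

\begin{lemma}\label{gates}
Let $h$ be a function of the mixed strategies of some given players, built from coordinates and constants by sums, products and maxima. One can add binary players so that, in every nearly optimal profile, $h$ equals a fixed affine function of one new player's probability. This holds whatever the payoffs of the given players are.

If no maxima are used, then for each profile of the given players the new players have exactly one nearly optimal choice. It varies continuously, has all coordinates in $[1/4,3/4]$, and leaves the new players indifferent.
\end{lemma}

\begin{proof}
Let $(f_j)$ consist of one or two multi-affine functions of the players introduced so far, with values in $[1/4,3/4]$. Add a player $x$ with incentive $\sum_jx_j-1/2$ and, for each $j$, a player $x_j$ with incentive $f_j-x$. If $x<\max_jf_j$, then some $x_j\ge7/8$, so $x\ge7/8$, a contradiction. If $x>\max_jf_j$, then every $x_j\le1/8$, so $x\le1/8$, again a contradiction. Hence $x=\max_jf_j$. With a single function, $x=f_1$ must be indifferent, so $x_1=1/2$.

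By affine rescaling, these gates compute any multi-affine function and any maximum of two such functions. A sum or product of two quantities is multi-affine once they have been copied to two different players. The lemma follows by induction on the formula for $h$.
\end{proof}

Now let $h$ be any continuous semi-algebraic function of the given players' profile. Extend it to the ambient Euclidean space by composing with the nearest-point projection. By the finiteness theorem, the open set $\{h>0\}$ has the form $\bigcup_j\bigcap_l\{P_{jl}>0\}$ for finitely many polynomials. So $h^+=\max(0,\max_j\min_lP_{jl})$ is positive exactly where $h$ is. Define $h^-$ in the same way from $-h$. Then $h^+-h^-$ has the sign of $h$ everywhere, and Lemma \ref{gates} applies to it.

We can therefore give $h$ as a {\it signal} to any binary player $x$ among the given players, by making the computed value of $h^+-h^-$ his incentive. In every nearly optimal profile,
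\begin{equation}\label{signal}
h>0\ \Longrightarrow\ x\ge7/8,\qquad h<0\ \Longrightarrow\ x\le1/8.
\end{equation}
The signal may depend on $x$ itself.

\subsection{The game $H$}
The players of $H$ include those of all the games $G^i$. Write $\sigma=(\sigma^1,\dots,\sigma^r)$ for their profile and define $\eta(\sigma)\in D$ by
$$\eta_s(\sigma)=\min(\sigma_s,\delta).$$
We add three kinds of binary players, together with the players needed to compute their incentives.
\begin{enumerate}
\item For $j=1,\dots,m+1$, there is a player whose probability $x$ we record as $w_j=8x-4$. His signal is $-\bar F_j(\eta(\sigma),w)$.
\item For each $i$ and $s\in A^i$, there is a player whose probability $x$ we record as $y_s=2x-1$. His signal is
$$\tau^i_s(\eta(\sigma),w)-\sigma^i_s-2a_iy_s.$$
\item For each $i$, there is a player who uses his first strategy, {\it alarm $i$}, with probability $a_i$. His incentive is the value of $\max_{s\in A^i}|y_s|-1/2$, computed as in Lemma \ref{gates}.
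\end{enumerate}
Let $L$ exceed a Lipschitz constant of $g^i$ on $\Sigma^i$ for every $i$. A player of $G^i$ who uses $s$ receives
$$g^i_s(\sigma^i)+2La_iy_s.$$
This is multi-affine in the strategies of the other players, so $H$ is a finite game. If alarm $i$ is deleted, then $G^i$ is a small world of the game that remains.

\subsection{The perfect equilibria of $H$}
Fix a $\delta$-perfect profile of $H$. It is nearly optimal. Write $\eta=\eta(\sigma)$.

First, $\bar F(\eta,w)=0$. For if $\bar F_j(\eta,w)>0$, then $w_j\le-3$ by \eqref{signal}, and so $\bar F_j(\eta,w)=w_j-\xi_{0,j}<0$ by Lemma \ref{hopf}. The other sign is excluded in the same way. Thus $(\eta,w)\in Z^i$ for exactly one $i$. Let $\tau=\tau^i(\eta,w)$, which is an equilibrium of $G^i(\eta^i)$.

Second,
\begin{equation}\label{force}
2a_iy_s=\tau_s-\sigma^i_s\qquad\text{for all }s\in A^i.
\end{equation}
For if the signal of $y_s$ is positive, then $y_s\ge3/4$, hence $a_i\ge7/8$, hence $2a_iy_s>1$, which makes the signal negative. Again the other case is symmetric.

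Third, $\sigma^i=\tau$. By \eqref{force}, the players of $G^i$ face the payoff vector $g^i(\sigma^i)+L(\tau-\sigma^i)$. If $s\in A^i$ is an inferior reply in $H$, then $\sigma^i_s\le\delta$, so $\sigma^i_s=\eta_s\le\tau_s$. Therefore
$$\bigl(g^i(\sigma^i)+L(\tau-\sigma^i)\bigr)\cdot(\tau-\sigma^i)\le0.$$
Since $\sigma^i\ge\eta^i$, \eqref{vi} gives $g^i(\tau)\cdot(\sigma^i-\tau)\le0$. Adding the two inequalities,
$$L|\tau-\sigma^i|^2\le\bigl(g^i(\tau)-g^i(\sigma^i)\bigr)\cdot(\tau-\sigma^i),$$
and the choice of $L$ forces $\sigma^i=\tau$.

Finally, $a_i>0$ because the profile is completely mixed. So \eqref{force} gives $y_s=0$ for all $s\in A^i$.

We have shown that every $\delta$-perfect profile belongs to one of the sets $C^i$ defined by
$$(\eta(\sigma),w)\in Z^i,\qquad\sigma^i=\tau^i(\eta(\sigma),w),\qquad y_s=0\ \text{ for all }s\in A^i.$$
These sets are closed and pairwise disjoint. Hence each connected set $K$ of perfect equilibria lies in a single $C^i$, and it projects into $\tau^i(Z^i)\subseteq U^i$. Equilibria are nearly optimal, so the incentive of $a_i$ is $-1/2$ throughout $K$. Thus alarm $i$ is an inferior reply to every profile in $K$, and deleting it makes $G^i$ a small world. The list is sustainable. \qed

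\subsection{Example}
In the Battle of the Sexes, let $\tau$ be constantly equal to the mixed equilibrium $\mu$. The players $w_j$ can then be dropped. There are four players $y_s$, with signals $\mu_s-\sigma_s-2ay_s$, and one alarm. However rarely the alarm sounds, the $y_s$ adjust so that the original players are pulled toward $\mu$ by exactly $L(\mu-\sigma)$.

This does not conflict with the invariance of the index under deletion of inferior replies. The game $H$ has Nash equilibria with $a=0$, $\sigma=\mu$ and any $y$ such that $\max_s|y_s|\le1/2$. At some of them the alarm is a best reply. It is perfection that reduces this continuum to $y=0$.

\section{The finest solution concepts}

The first two subsections verify the properties of $\Phi_p$. The arguments are modelled on those of Mertens \cite{M89,M92}, with Lemma \ref{approx} taking the place of excision.

\subsection{Locating solutions}
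Call a selection {\it interior in $U$} if its graph lies in the closure of
$$\{(\eta,\sigma)\in E\mid\sigma\in K,\ \eta_s>0\text{ for all }s\}$$
for some compact $K\subseteq U$.

\begin{lemma}\label{locate}
Let $U\subseteq\Sigma$ be open.
\begin{enumerate}
\item[(a)] There is a semi-algebraic selection of degree $d(G,U)$ that is interior in $U$.
\item[(b)] $U$ contains a $p$-sustainable set iff $p\nmid d(G,U)$.
\item[(c)] If no open neighborhood of a compact set $K$ has order divisible by $p$, then $K$ contains a $p$-sustainable set.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a semi-algebraic selection in $U$ of this degree. Let $X$ be the closure of the part of its graph where all trembles are positive. Substituting $(1-t)\eta+t(\delta,\dots,\delta)$ for $\eta$ in $F$ and $\tau$ gives a system of the same degree. Its graph lies in any given neighborhood of $X$ when $t>0$ is small. Apply Lemma \ref{approx}.

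(b) Necessity holds by definition. For sufficiency, take the selection from (a). Its labels over $\eta=0$ form a compact semi-algebraic set of perfect equilibria, with finitely many components $K_j$. Choose disjoint open neighborhoods of these components. Over a small cube all labels lie in their union, so the selection splits into parts, one for each $K_j$. Some part has degree not divisible by $p$. Restricted to smaller cubes, this part is a selection in any given neighborhood of its $K_j$. So that $K_j$ is $p$-sustainable.

(c) By (b), the $1/j$-neighborhood of $K$ contains a $p$-sustainable set $K_j$. A subsequence converges in the Hausdorff metric to a compact connected set of perfect equilibria in $K$. Every open neighborhood of the limit contains some $K_j$, so the limit is $p$-sustainable.
\end{proof}

\subsection{The properties of $\Phi_p$}\label{props}
Axioms A2 and A3 hold by definition.

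For A1, let $\pi_\eta$ be the nearest-point projection onto $\Sigma(\eta)$, and consider
\begin{equation}\label{nash}
F(\eta,z)=z-\pi_\eta(z+g(z)),\qquad\tau(\eta,z)=z\qquad(z\in\R^A).
\end{equation}
By \eqref{vi} this is a selection. Its degree is one because $\pi_\eta$ is bounded. So $d(G,\Sigma)=1$, and Lemma \ref{locate}(b) gives a solution. Moreover, over a small cube, the part of \eqref{nash} near a Nash component $C$ is a selection whose degree is the index of $C$ (see \cite{DG}). By Lemma \ref{locate}(c), {\it every component whose index is not divisible by $p$ contains a $p$-sustainable set.}

For A4, let $K$ be $p$-sustainable. Let $s$ be a strategy that is an inferior reply to every completely mixed profile in some neighborhood of $K$, and let $G'$, with strategy space $\Sigma'\subset\Sigma$, be the game without $s$. For a small open neighborhood $U$ of $K$, take a selection that is interior in $U$ and has degree not divisible by $p$. On its graph $\sigma_s=\eta_s$. Its restriction to the face $\eta_s=0$ is therefore a selection for $G'$ in $U\cap\Sigma'$. Every neighborhood of $K\cap\Sigma'$ in $\Sigma'$ contains such a set $U\cap\Sigma'$. By Lemma \ref{locate}(c), $K\cap\Sigma'$ contains a solution of $G'$.

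For A5, take a selection for $H$, set the outsiders' trembles to zero, and project the labels. The result is a selection for $G$ of the same degree. So Lemma \ref{locate}(c) applies to the projection of any solution of $H$. This proves Theorem \ref{thm main}(a).

\begin{proposition}\label{more}
The concept $\Phi_p$ has the following further properties.
\begin{enumerate}
\item[(a)] A solution contains a solution of any game obtained by deleting a weakly dominated strategy.
\item[(b)] Every solution contains a proper equilibrium.
\item[(c)] Let $\bar G$ be obtained from $G$ by adding a duplicate of a mixed strategy, or let $G$ be a small world of $\bar G$. An open set contains a solution of $G$ iff its preimage contains a solution of $\bar G$.
\item[(d)] If two games are played independently by disjoint sets of players, a product of open sets contains a solution iff both factors do.
\end{enumerate}
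\end{proposition}

\begin{proof}
(a) The argument for A4 covers this case.

(b) Take a selection of degree $k\ne0$ in a neighborhood of the solution. For any continuous $\phi:\R^A\to D$, its graph contains a point with $\eta=\phi(\sigma)$. To see this, let $c:\R^A\to D$ be the nearest-point projection and $\eta^0$ the center of $D$. The homotopy
$$(\theta,z)\mapsto\bigl(\theta-t\phi(\tau(c(\theta),z))-(1-t)\eta^0,\ F(c(\theta),z)\bigr)$$
has all its zeros in $Z$, and it has degree $k$ at $t=0$. So it has a zero at $t=1$. Given $\eps\in(0,1)$ and an integer $j$, apply this with
$$\phi_s(\sigma)=\delta\,\eps^{\,\sum_{s'\in S_n}\min\{1,\ j(g_{s'}(\sigma)-g_s(\sigma))^+\}}\qquad(s\in S_n).$$
Let $(\eta,\sigma)$ be a limit point as $j\to\infty$. Then $\sigma$ is completely mixed. If $g_s(\sigma)<g_{s'}(\sigma)$ for $s,s'\in S_n$, then $\sigma_s=\eta_s\le\eps\eta_{s'}\le\eps\sigma_{s'}$. So $\sigma$ is $\eps$-proper in the sense of \cite{My78}. Now let $\eps$ and the neighborhood shrink.

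(c) By Lemma \ref{locate}(b) it suffices to transfer selections in both directions, preserving the degree. Suppose that $\bar s$ duplicates $\mu$. Let $\lambda$ be the linear map that fixes $\R^A$ and sends $\bar s$ to $\mu$. It maps $\bar\Sigma(\bar\eta)$ onto $\Sigma(\lambda\bar\eta)$, so $\bar\sigma\in\bar\Sigma(\bar\eta)$ is an equilibrium of $\bar G(\bar\eta)$ iff $\lambda\bar\sigma$ is one of $G(\lambda\bar\eta)$. In one direction, set $\bar\eta_{\bar s}=0$ and apply $\lambda$ to the labels. In the other, over a smaller cube, use $F(\lambda\bar\eta,z)$ with the label $\bar\eta-\lambda\bar\eta+\tau(\lambda\bar\eta,z)$.

For small worlds, one direction was proved under A5. For the other, append to a selection for $G$ the equations \eqref{nash} of the outsiders, with the insiders' profile set equal to $\tau$. Scaling $\pi_\eta$ down to zero shows that the degree does not change.

(d) The product of two selections is a selection, and degrees multiply. The converse follows from A5.
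\end{proof}

\subsection{Games with a prescribed graph}\label{prescribed}
To tell the primes apart we need games whose orders can be computed. Let $Y\subset\R^b\times\R^{b'}$ be a smooth submanifold that is the zero set of a polynomial $Q(v,w)$. Suppose that $w\in[-1,1]^{b'}$ whenever $(v,w)\in Y$ and $v$ is small.

The game $G_Y$ has binary players $x_0,\dots,x_b$ whose first strategies are strictly dominated. Put $v_j=x_j-x_0$. It has $b'$ more binary players, whose probabilities $x$ we record as $w_j=8x-4$. Each of them has the incentive $Q(v,w)$, computed without maxima as in Lemma \ref{gates}. Let $U$ be the set of profiles where all $|w_j|<2$.

Let $\delta$ be small, and consider an equilibrium of $G_Y(\eta)$ in $U$. Each $x_j$ equals the tremble on the dominated strategy, so $v=v(\eta)$ is a linear function of $\eta$. By \eqref{signal}, $Q(v,w)=0$. Conversely, by Lemma \ref{gates}, each $w$ with $(v(\eta),w)\in Y$ arises from exactly one equilibrium. The part of $E$ in $D_\delta\times U$ is thus a copy of
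\begin{equation}\label{copy}
\{(\eta,w)\mid\eta\in D_\delta,\ (v(\eta),w)\in Y\}.
\end{equation}
Let $B_t\subset\R^b$ be the open Euclidean ball of radius $t$ about $0$, and let $Y_t$ be the part of $Y$ over it. A superscript $+$ denotes one-point compactification.

\begin{lemma}\label{collapse}
Suppose that $G_Y$ has a selection in $U$ of degree $k$, with $m$ unknowns. Then for small $t$ there is a map $S^{b+m}\to Y_t^+\wedge S^m$ whose composite with the projection to $B_t^+\wedge S^m=S^{b+m}$ has degree $k$.
\end{lemma}

\begin{proof}
Fix all trembles at $\delta/2$ except those on the dominated strategies of $x_1,\dots,x_b$. The parameter is then $v\in(-\delta/2,\delta/2)^b$. The map $(v,F)$ has degree $k$ at its compact zero set $Z_0$. By \eqref{copy} the labels define a map $Z\to Y$. As $Y$ is a neighborhood retract, this extends to a map $\psi=(\psi_v,\psi_w)$ from a neighborhood of $Z$ to $Y$. Since $\psi_v=v$ on $Z$, the linear homotopy from $(v,F)$ to $(\psi_v,F)$ has zero set $Z_0$ throughout. So $(\psi_v,F)$ also has degree $k$.

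Take a compact neighborhood $N$ of $Z_0$ in the domain. Choose $t$ and an open ball $B'\subset\R^m$ about $0$ so that $(\psi_v,F)$ maps no point of $\partial N$ into $B_t\times B'$. Then $(\psi,F)$ maps an open subset of $N$, namely the preimage of $Y_t\times B'$, properly to $Y_t\times B'$. Send the rest of $S^{b+m}$ to the point at infinity.
\end{proof}

For a prime $q$, let $Y=\{(v,w)\in\CC\times\CC\mid w^q=v\}$, with $Q=|w^q-v|^2$. The equation $w^q-v(\eta)=0$ defines a selection in $U$ of degree $q$. The projection $Y_t^+\to B_t^+$ is a map of two-spheres of degree $q$, so by Lemma \ref{collapse} every selection in $U$ has degree divisible by $q$. Hence
\begin{equation}\label{orderq}
d(G_Y,U)=q.
\end{equation}

\subsection{Completing the proofs of Theorems \ref{thm sust} and \ref{thm main}}\label{wrap}
Let $\Phi$ satisfy A1--A5 and let $(G^i,U^i)_i$ be sustainable. We claim that {\it some $U^i$ contains a $\Phi$-solution.} Take $H$ as in Definition \ref{def sust}. By A1--A3 it has a solution $K$ that is a connected set of perfect equilibria. Take the corresponding $i$, and delete the strategies in part (1) of the definition one at a time. Those not yet deleted remain inferior replies on $K$, because no best reply is removed. So by A4, $K$ contains a solution of the final game. By A5 its projection, which lies in $U^i$, contains a solution of $G^i$.

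Applied to $\Phi_p$, the claim shows that no prime $p$ divides all the orders of a sustainable list. This completes the proof of Theorem \ref{thm sust}.

For Theorem \ref{thm main}(b), let $I\subseteq\Z$ be the ideal generated by the orders of all pairs $(G,U)$ such that $U$ contains no $\Phi$-solution. If $1\in I$, then finitely many of these pairs form a sustainable list by Theorem \ref{thm sust}, contrary to the claim. So $I\subseteq p\Z$ for some prime $p$. An open set that contains a $p$-sustainable set has order outside $p\Z$, and therefore contains a $\Phi$-solution. Thus $\Phi_p\preceq\Phi$.

For (c), let $p\neq q$. By Lemma \ref{locate}(b), the set $U$ in \eqref{orderq} contains a $p$-sustainable set and no $q$-sustainable set.

Finally, a finest concept is equivalent to some $\Phi_p$ by (a) and (b). Conversely, suppose that $\Psi\preceq\Phi_p$ satisfies the axioms. By (b), $\Phi_q\preceq\Psi\preceq\Phi_p$ for some $q$, and $q=p$ by (c). So $\Phi_p$ is finest. \qed

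\section{Comparison with stability}

Let $\ell=|A|$, and let $X^\circ_\delta$ be the part of a set $X$ that lies over the open cube $D^\circ_\delta=(0,\delta)^A$. All coefficients are in $\Z_p$, and $H^{BM}$ is Borel--Moore homology. For compact semi-algebraic $X\subseteq E$, the group $H^{BM}_\ell(X^\circ_\delta)$ is the ordinary homology of the part of $X$ over $D_\delta$ relative to the part over $\partial D_\delta$.

Call a compact semi-algebraic set $X\subseteq E$ a {\it $p$-stable germ} if it is the closure of its part over positive trembles and, for all small $\delta$, the set $X^\circ_\delta$ is connected and the projection
$$H^{BM}_\ell(X^\circ_\delta)\to H^{BM}_\ell(D^\circ_\delta)=\Z_p$$
is nonzero. The {\it $p$-stable sets} of Mertens \cite{M89,M91} are the Hausdorff limits of the fibers $X_0=\{\sigma\mid(0,\sigma)\in X\}$ of such germs.

We use duality in the following form (see \cite[Appendix B]{F}). Let $Z$ be a semi-algebraic set that is closed in an open set $O\subseteq\R^{\ell+m}$. Then $H_\ell^{BM}(Z)\cong H^m(O,O\setminus Z)$, compatibly with restriction to open subsets. If $Z$ is the zero set of $F:O\to\R^m$, let $[F]$ be the class dual to the pullback of the generator of $H^m(\R^m,\R^m\setminus0)$. If $Z$ is proper over $D^\circ_\delta$, then the projection of $[F]$ is computed by restricting the dual class to one fiber. Up to a sign that depends only on $\ell$ and $m$, it is the degree of $F(\eta,\cdot)$ modulo $p$.

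\subsection{Proof of Theorem \ref{thm stable}(a)}
Let $U$ be an open neighborhood of a $p$-sustainable set $K$. Take a semi-algebraic selection in $U$ whose degree is not divisible by $p$. Apply Hardt's theorem to the function $\max_s\eta_s$ on the part of $Z$ over positive trembles. For small $\delta$, it shows that each of the finitely many components of $Z^\circ_\delta$ stays connected over all smaller open cubes. The degrees of $F$ along these components add up to the degree of the selection, so one of them is not divisible by $p$.

Let $X$ be the closure of the image of that component in $E$. By properness, taking the closure adds no points over $D^\circ_\delta$. The image of $[F]$ projects to a nonzero class, so $X$ is a $p$-stable germ, and $X_0\subseteq U$. Letting $U$ shrink to $K$ and taking a Hausdorff limit gives a $p$-stable subset of $K$. \qed

\subsection{Proof of Theorem \ref{thm stable}(b)}
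We use enabling strategies and generic local triviality, following Govindan and Wilson \cite{GW01,GW02}. Let $T$ be the set of terminal nodes, and let $\gamma_t>0$ be the product of the probabilities of Nature's moves on the path to $t$. Let $e(\sigma)_{n,t}$ be the total probability of the pure strategies of $n$ that do not preclude $t$. Thus $e$ is a linear map into $\R^m$, where $m$ is $|T|$ times the number of players, and $e(\sigma)$ determines the outcome. Payoff vectors $u=(u_{n,t})$ belong to $\R^m$ too. Put
$$P(\eta)=e(\Sigma(\eta)),\qquad\kappa(x)_{n,t}=\gamma_t\prod_{n'\ne n}x_{n',t}.$$
Products and quotients of vectors are taken coordinatewise below.

A profile $\sigma\in\Sigma(\eta)$ is an equilibrium of the perturbed game iff $x=e(\sigma)$ is the point of $P(\eta)$ nearest to $x+u\kappa(x)$. Let $x(\eta,z)$ be the point of $P(\eta)$ nearest to $z\in\R^m$. For $\eta$ in a fixed open cube, $\kappa$ is positive on $P(\eta)$, and so
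$$\Gamma(\eta,z)=\frac{z-x(\eta,z)}{\kappa(x(\eta,z))}$$
is a continuous semi-algebraic map to $\R^m$ that does not depend on $u$. The set $M=\Gamma^{-1}(u)$ is the image of the equilibrium graph over this cube under
\begin{equation}\label{toM}
(\eta,\sigma)\mapsto\bigl(\eta,\ e(\sigma)+u\kappa(e(\sigma))\bigr).
\end{equation}
In particular $M$ is proper over the cube.

For $u$ outside a lower-dimensional semi-algebraic set, two things hold. The game has finitely many equilibrium outcomes \cite{KW,GW01}, so each connected set of equilibria has a single outcome. And by Hardt's theorem there is an open ball $B$ about $u$ and a homeomorphism $\Gamma^{-1}(B)\cong B\times M$ that turns $\Gamma$ into the projection to $B$. Fix such a $u$. For each open $M'\subseteq M$, duality and the K\"unneth formula give
$$H^{BM}_\ell(M')\cong H^m\bigl(B\times M',(B\setminus\{u\})\times M'\bigr)\cong H^0(M').$$
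So classes in $H_\ell^{BM}(M')$ are locally constant functions on $M'$, and $[\Gamma-u]$ is the function $1$.

Let $X$ be a $p$-stable germ and let $\delta$ be small. The map \eqref{toM} sends $X^\circ_\delta$ properly onto a closed subset $W$ of $M^\circ_\delta$. Take a class of $X^\circ_\delta$ with nonzero projection and push it forward. The result is a locally constant function on $M^\circ_\delta$ that vanishes off $W$. Let $\alpha_j$ be its value on the component $M_j$ of $M^\circ_\delta$, and let $k_j$ be the degree of $\Gamma(\eta,\cdot)-u$ along $M_j$. The projection of the class is $\pm\sum_j\alpha_jk_j$, which is nonzero. Hence for some $j$ we have $M_j\subseteq W$ and $p\nmid k_j$.

It remains to label $M_j$. For each $n$, the map $e_n$ from $n$'s mixed strategies onto its image has a continuous right inverse $\rho_n$, obtained by triangulating the image and lifting the vertices. Write $\bar\eta_n=\sum_{s\in S_n}\eta_s$ and put
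$$\tau_n(\eta,z)=\eta_n+(1-\bar\eta_n)\,\rho_n\!\left(\frac{x_n(\eta,z)-e_n(\eta_n)}{1-\bar\eta_n}\right).$$
Then $\tau\in\Sigma(\eta)$ and $e(\tau)=x(\eta,z)$. On $M_j$, the pair $(\eta,\tau)$ therefore lies in the compact semi-algebraic set
$$\tilde X=\{(\eta,\sigma')\in E\mid\eta\in D_\delta,\ e(\sigma')=e(\sigma)\text{ for some }(\eta,\sigma)\in X\}.$$
Remove the other components from the domain of $\Gamma-u$, and reparametrize by the affine map from $D_\delta$ onto $[\eps,\delta-\eps]^A$. For small $\eps$ this gives a system over $D_\delta$ of degree $k_j$ whose graph is as close to $\tilde X$ as we wish. Lemma \ref{approx} yields a selection of degree $k_j$ with graph in $\tilde X$. Restricting it to smaller cubes and using Lemma \ref{locate}(c), we find a $p$-sustainable set in $\tilde X_0$. It has the same outcome as $X_0$.

Since there are finitely many outcomes, each $p$-stable set has the outcome of some such $X_0$. So every $p$-stable outcome is $p$-sustainable. The converse follows from part (a). \qed

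\subsection{Proof of Theorem \ref{thm stable}(c)}
Apply subsection \ref{prescribed} to the blow-up of $\CC^p$ at the origin. That is, let $Y$ consist of the pairs $(v,w)$ in which $v\in\CC^p$ and $w$ is the orthogonal projection onto a complex line containing $v$. The equations are $w=w^*=w^2$, $\operatorname{tr}w=1$ and $wv=v$, and $Q$ is the corresponding sum of squares.

The part of \eqref{copy} over any small open cube is a connected orientable manifold. Its projection to the cube is proper, and is a diffeomorphism where $v(\eta)\ne0$. So it has degree one. Its closure is therefore a $q$-stable germ for every $q$, with fiber in $U$.

On the other hand, $Y_t^+$ is the Thom space of the tautological line bundle over $\CC P^{p-1}$, which is homeomorphic to $\CC P^p$. Its top cohomology class modulo $p$ is $\omega^p$, where $\omega$ has degree two. This class is the image of $\omega$ under a Steenrod operation: $P^1$ if $p$ is odd and $Sq^2$ if $p=2$. These operations are natural and commute with suspension \cite[Section 4.L]{Ha}. Any map $S^{2p+m}\to\CC P^p\wedge S^m$ pulls the suspension of $\omega$ back to zero, and hence pulls the top class back to zero as well. By Lemma \ref{collapse}, $p$ divides $d(G_Y,U)$. So $U$ contains no $p$-sustainable set. \qed

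\subsection{Proof of Corollary \ref{cor}}
Take $p$ from Theorem \ref{thm main}(b). Suppose that a Nash component contains a $p$-sustainable set. A neighborhood that meets no other component contains a $\Phi$-solution, and by A3 this solution lies in the component. Now use subsection \ref{props} and Theorem \ref{thm stable}(b). A regular equilibrium is a component of index $\pm1$. \qed

\section{Conclusion}

Five of the standard requirements fix how far refinement can go. They force a theory to accept every open set of order one, and no other open set is accepted by all theories. Beyond that, the only freedom that a finest theory has is the choice of a prime. In generic extensive-form games Mertens' definition already attains the limit. A theory that rejects the mixed equilibrium of the Battle of the Sexes, as Myerson wished, must give up one of the five axioms. Selection by positive index gives up small worlds, since two independent copies of that equilibrium together have index $+1$.

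Two questions remain. The game $H$ has many players and is far from generic, so our proof needs the axioms on the domain of all finite games. We do not know the finest concepts when the number of players is bounded. Also, we used perfection to ensure that the alarm sounds with positive probability, and we do not know whether the exclusion of weakly dominated strategies would suffice in its place.

\appendix
\section{Proof of Lemma \ref{approx}}

We use the $\ell_\infty$-norm, and may assume that $X$ is nonempty. Let $c:\R^A\to D$ truncate each coordinate to $[0,\delta]$. Put
$$\hat D=[-\delta,2\delta]^A,\qquad\hat X=\{(\theta,\sigma)\in\hat D\times\Sigma\mid(c(\theta),\sigma)\in X\}.$$
The set $\hat X$ is compact and semi-algebraic. By the triangulation theorem there is a continuous semi-algebraic retraction $r$ onto $\hat X$ from a neighborhood $N$ in $\R^A\times\R^A$. Shrink $N$ so that $r$ moves points by less than $\delta/2$. By compactness there is $\eps>0$ such that $(\theta,\sigma)\in N$ whenever $\theta\in\hat D$ and $(c(\theta),\sigma)$ is within $\eps$ of $X$.

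Let $(O,F,\tau)$ be a system as in the statement. Replace $O$ by a bounded semi-algebraic relatively open neighborhood of $Z$ whose closure lies in the old domain, and on whose closure $(\eta,\tau)$ is at distance less than $\eps$ from $X$. Then replace $F$ and $\tau$ by close polynomial approximations. As $F$ does not vanish on the relative boundary of $O$, the zero set is still compact and the degree is still $k$. The distance to $X$ is still less than $\eps$.

We now take $(\theta,z)$ as the unknowns, where $\theta$ is in the interior of $\hat D$ and $(c(\theta),z)\in O$. Write
$$\bigl(\theta'(\theta,z),\ \tau'(\theta,z)\bigr)=r\bigl(\theta,\ \tau(c(\theta),z)\bigr)\in\hat X.$$
For $\eta\in D$ and $t\in[0,1]$, let
$$F_t(\eta,\theta,z)=\bigl((1-t)\theta+t\theta'(\theta,z)-\eta,\ F(c(\theta),z)\bigr).$$
At any zero, $\|\theta-\eta\|\le\delta/2$ and $(c(\theta),z)\in Z$. So the zero set of the homotopy is compact. The map $F_0$ has degree $k$, and hence so does $F_1$. At a zero of $F_1$ we have $(\eta,\tau')\in\hat X$ with $\eta\in D$, which means that $(\eta,\tau')\in X$. Thus $F_1$, with the label $\tau'$, is the required semi-algebraic system. \qed

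\end{document}
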